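\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newcommand{\F}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\epsilon}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}~~}

\title{Euclidean spanners in high dimension: neither short nor thin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In constant dimension every point set has a spanner that is sparse, light and of small hop-diameter, and Elkin and Solomon found the optimal tradeoff between these parameters. In high dimension even the number of edges is not understood. Har-Peled, Indyk and Sidiropoulos obtained stretch $O(t)$ with $\tilde O(n^{1+1/t^2})$ edges. The published lower bounds apply only to spanners with two hops or with small stretch.

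We prove a lower bound for every stretch and any number of hops. For every $t\ge1$ there are $n$ points in Euclidean space all of whose $t$-spanners have
\[
\Omega\Big(n\cdot 2^{(\log n)^{1-o(1)}/t^4}\Big)
\]
edges. Thus near-linear size forces stretch $(\log n)^{1/4-o(1)}$, while stretch $O(\sqrt{\log n})$ is known to suffice. For $t\ge 2^{(\log\log n)^{0.9}}$ the bound reads $\Omega(n^{1+t^{-4-o(1)}})$. It holds even for directed spanners with abstract Steiner vertices, and it yields lower bounds on degree and lightness. In $\ell_1$ the term $t^4$ becomes $t^2$.

The proof places a dense graph of large girth in a Hamming cube of small dimension without creating shortcuts. Its main tool is a locally testable linear sketch for small sets, of nearly optimal length.
\end{abstract}

\section{Introduction}

\noindent{\bf 1.1~~Euclidean Metrics.}~~
Let $Q$ be a set of $n$ points in $\mathbb R^d$. A graph on $Q$, with edges weighted by their lengths, is a \emph{$t$-spanner} if any two points $x,y$ are joined by a path of weight at most $t\|x-y\|$. Its \emph{lightness} is its weight divided by that of a minimum spanning tree. For constant $d$ and $t>1$, Elkin and Solomon \cite{ES15} constructed spanners with constant degree and with logarithmic lightness and hop-diameter, as conjectured by Arya et al.\ \cite{ADMSS95}. Their bounds on size, degree and lightness grow exponentially with $d$, and so they give no information when $d$ is about $\log n$.

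The basic result for high dimension is due to Har-Peled, Indyk and Sidiropoulos \cite{HIS13}: stretch $O(t)$ can be achieved with $\tilde O(n^{1+1/t^2})$ edges. Filtser and Neiman \cite{FN22} added lightness $\tilde O(n^{1/t^2})$. For spanners whose paths have only two hops, the exponent $\Theta(1/t^2)$ is optimal \cite{HIS13,KP26}. The hard instance there is the Hamming cube, and it stops being hard when more hops are allowed. Indeed, Krauthgamer and Petruschka \cite{KP26} showed that the cube has a three-hop $O(1)$-spanner with $O(n\log\log n)$ edges. They asked the following.

\begin{question}[\cite{KP26}]\label{q1}
Do $n^{1+o(1)}$ edges always suffice for a Euclidean $O(1)$-spanner?
\end{question}

We know of no published superlinear lower bound for large constant stretch and unrestricted hops. We prove one in a very permissive model. A \emph{Steiner $t$-spanner} for $Q$ is a directed graph $S$, with arbitrary nonnegative weights and arbitrary additional vertices, such that $\|x-y\|\le d_S(x,y)\le t\|x-y\|$ for all $x,y\in Q$. An ordinary spanner becomes one when each edge is replaced by two arcs. Put
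\[
\gamma(n)=2^{(\log\log n)^{4/5}}=(\log n)^{o(1)}.
\]

\begin{theorem}\label{main}
For every sufficiently large $n$ and every $t\ge1$ there is a set of $n$ points in $\mathbb R^d$, $d\le\log n+1$, every Steiner $t$-spanner of which has $\Omega\big(n^{1+1/(t^4\gamma(n))}\big)$ arcs. There is also a set of at most $n$ points every ordinary $t$-spanner of which has lightness at least $n^{1/(t^4\gamma(n))}/\gamma(n)$. The constants do not depend on $t$.
\end{theorem}

There are three consequences; see also Table~\ref{tab}.
\begin{itemize}
\item The best stretch that can be guaranteed with $n\cdot\mathrm{polylog}\,n$ edges lies between $(\log n)^{1/4-o(1)}$ and $O(\sqrt{\log n})$. The same lower bound holds for polylogarithmic degree and for polylogarithmic lightness.
\item For $t\ge2^{(\log\log n)^{0.9}}$, the optimal size lies between $\Omega(n^{1+t^{-4-o(1)}})$ and $\tilde O(n^{1+O(t^{-2})})$.
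\item Every stretch $t=(\log n)^{o(1)}$, and in particular every constant stretch, requires $n\cdot2^{(\log n)^{1-o(1)}}$ edges.
\end{itemize}
The theorem falls short of a complete answer in two ways. The power of $t$ is $4$, against $2$ in the upper bound. Also, because of the factor $\gamma(n)$, it does not settle Question~\ref{q1}. It shows only that the $o(1)$ there cannot be much smaller than $1/\gamma(n)$.

\begin{table}[ht]
\centering\footnotesize
\begin{tabular}{|c|c|c|c|c|}
\hline Reference & Norm & Bound & Hops & Number of edges for stretch $t$\\
\hline \cite{HIS13} & $\ell_2$ & upper & & $\tilde O(n^{1+O(1/t^2)})$\\
\hline \cite{ADDJS93} & any & upper & & $n^{1+O(1/t)}$\\
\hline \cite{HIS13,KP26} & $\ell_2$ & lower & $2$ & $n^{1+\Omega(1/t^2)}$\\
\hline \cite{HIS13,KP26} & $\ell_1$ & lower & $2$ & $n^{1+\Omega(1/t)}$\\
\hline \cite{AZ23} & $\ell_2$ & lower & any & nearly $n^2$, for $t<\sqrt2$ only\\
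\hline\hline {\bf New} & $\ell_2$ & lower & any & $\Omega(n^{1+1/(t^4\gamma(n))})$\\
\hline {\bf New} & $\ell_1$ & lower & any & $\Omega(n^{1+1/(t^2\gamma(n))})$\\
\hline
\end{tabular}
\caption{\label{tab}\footnotesize Previous and new bounds for spanners in high dimension.}
\end{table}

\head{1.2~~Other Norms.}
Our point sets consist of copies of a subset of the Hamming cube, so the argument is not tied to the Euclidean norm.

\begin{theorem}\label{lq}
For $1\le q\le2$, Theorem~\ref{main} holds in $\ell_q$ with $t^{2q}$ in place of $t^4$.
\end{theorem}

In particular, near-linear size in $\ell_1$ forces stretch $(\log n)^{1/2-o(1)}$. For $q>2$ the Euclidean bounds carry over, in a larger dimension, because finite Euclidean sets embed isometrically in $\ell_q$. Both theorems come from the following statement about the cube.

\begin{theorem}\label{graph}
There is a constant $c$ with the following property. Let $N$ be sufficiently large, let $\Delta=2^{c(\log N)^{3/4}(\log\log N)^2}$, and let $r\ge1$ satisfy $r^2\Delta\le N$. Then there are a set $Q\subseteq\{0,1\}^N$, a connected $D$-regular graph $G$ on $Q$, and numbers $w,\rho>0$ such that:
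\begin{enumerate}
\item $\log D\ge N/(r^2\Delta)$, and $G$ has girth greater than $4\rho$.
\item Adjacent points have Hamming distance at most $w$, and distinct points have Hamming distance at least $w/\Delta$.
\item Points at Hamming distance at most $rw$ have distance at most $\rho$ in $G$.
\end{enumerate}
\end{theorem}

\head{1.3~~Our and Previous Techniques.}
For general metrics, lower bounds come from dense graphs of large girth. The standard examples are expanders, which do not embed well in Euclidean space. Arzhantseva, Guentner and \v Spakula \cite{AGS12} and Ostrovskii \cite{Ost12} got around this by passing to a cover. Give each edge of a base graph $H$ its own coordinate, and map each walk to the sum modulo $2$ of its edges. The resulting points form a graph of large girth in a Hamming cube. The dimension is $|E(H)|$, however, which is exponential in the girth.

We keep this outline and replace the unit vectors by short \emph{labels}. We need every sum of labels that has small Hamming weight to be a sum of few labels. This is a form of local testability. Its connection with embeddings in $\ell_1$ is due to Gopalan, Vadhan and Zhou \cite{GVZ14}. The Reed--Muller ``short code'' of Barak et al.\ \cite{BGHMRS15} gives labels of length about $k^{\log r}$, when edges have $k$-bit names and sums of $r$ labels are to be handled. We obtain length $(rk)^{1+o(1)}$. A graph with degree $D$ and girth about $r$ has $k\approx r\log D$, which explains the factor $r^2$ in Theorem~\ref{graph}.

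The labels are built in two stages. First, an edge is written as a tuple of multivariate polynomials and cut into $k^{1+o(1)}$ short overlapping pieces. Second, the set of all the pieces is compressed by a single linear sketch. Using one sketch for all pieces, rather than one per position, is what keeps the length nearly optimal.

The sketch is built recursively. Each step splits a vector into chunks, keeps two chunks, and adds hashes of the others into an accumulator. The hashes of different chunks commute, so they form a grid, just as the variables of a polynomial do in the first stage. One gluing lemma (Lemma~\ref{glue}) therefore analyzes both stages. It says that small, consistent sets on the two-dimensional faces of a grid are exactly the projections of one small set.

\head{1.4~~Related Work.}
Several ingredients are borrowed. Our hash functions are the lossless expanders of Kalev and Ta-Shma \cite{KT22}, who built on Guruswami, Umans and Vadhan \cite{GUV09}. The gluing lemma is a version, for lists taken modulo $2$, of the plane-versus-plane arguments used for low-degree tests and tensor codes \cite{RS97,BS06,Vid15}. Agreement tests for lists were studied by Gotlib and Kaufman \cite{GK23}. Checking polynomial identities pointwise is standard in probabilistically checkable proofs. The base graph follows Margulis \cite{Mar82}, and the final count of edges is a cycle-space argument in the spirit of Rabinovich and Raz \cite{RR98}. Directed Steiner spanners in high dimension were introduced for stretch $1+\eps$ by Andoni and Zhang \cite{AZ23}; see \cite{KP26} for later work in that regime.

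\head{1.5~~Structure of the Paper.}
Section~\ref{sec2} describes the point set. Section~\ref{sec3} analyzes it, and most of the work is in Sections~\ref{secglue} and~\ref{seccomp}. The appendix proves the form of the theorem of \cite{KT22} that we use.

\head{1.6~~Preliminaries.}
Logarithms are to base $2$, and $[k]=\{1,\dots,k\}$. We identify subsets of a finite set with vectors over $\F_2$. Thus $Z+Z'$ is the symmetric difference, even when $Z,Z'$ lie in a vector space. For a map $f$ define
\[
f_*Z=\{b:\ |Z\cap f^{-1}(b)|\text{ is odd}\}.
\]
The operation $f_*$ is additive, $(g\circ f)_*=g_*f_*$, and $2|f(Z)|-|Z|\le|f_*Z|\le|Z|$.

A family of maps $(f_y)_{y\in Y}$ is \emph{$(W,\eps)$-lossless} if the average of $|f_{y*}Z|$ over $y\in Y$ is at least $(1-\eps)|Z|$ whenever $|Z|\le W$. We call $y$ a \emph{seed}. For $W\ge2$ and $\eps<1$ this has two consequences. Two distinct points collide for at most an $\eps$-fraction of the seeds. Also, a set of size at most $W$ is empty if all its images are empty.

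\begin{theorem}[after \cite{KT22}]\label{KT}
Let $p$ be prime, let $U$ be a finite-dimensional vector space over $\F_p$, and let $\emptyset\ne Y\subseteq\F_p$. Let $d,h,s$ be positive integers with $d,h\le p$ and $h^s>2W$. On the polynomials of degree less than $d$ with coefficients in $U$, the maps
\[
f\mapsto f\bmod(X-y)^s\qquad(y\in Y)
\]
form a $(W,4shd/|Y|)$-lossless family.
\end{theorem}

The bound does not depend on the dimension of $U$. This is important below.

\section{The Construction}\label{sec2}

We define a base graph, encode each of its edges by a record, spread each record over several tables, and sketch the tables.

\subsection{Parameters}
Let $L$ be a sufficiently large integer. Fix a prime $p$ with $L^{1/4}\le\log p\le L^{1/4}+2$, and put
\[
W=2^L,\qquad\Gamma=2^{L^{3/4}\log^2L},\qquad\F=\F_p,\qquad s=L+2,\qquad K=\lfloor p/L^3\rfloor.
\]
Here $W$ bounds the size of the sets that we decode, and we can afford to lose factors of $\Gamma^{O(1)}$. The construction also depends on integers $m\ge3$ and $0\le m_0\le m$ with $p^m\le W/4$. In particular $m\le L^{3/4}$. They are chosen in Section~\ref{secpar}. All implicit constants are absolute.

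\subsection{The Base Graph}
In $\F[X_1,\dots,X_m]$ let $\Theta_i=X_i^K-X_{i+1}$ for $i<m$, and let $\Theta_m=X_m^K$. Then
\[
R=\F[X_1,\dots,X_m]/(\Theta_1,\dots,\Theta_m)\ \cong\ \F[X_1]/(X_1^{K^m}).
\]
Each element of $R$ has a unique \emph{reduced} representative, of degree less than $K$ in every variable. Let $A$ be the set of reduced polynomials in $X_1,\dots,X_{m_0}$. These correspond to the polynomials in $X_1$ of degree less than $K^{m_0}$.

The matrices $\mathrm{Id}+X_1u$, with $u\in R^{2\times2}$, are well defined modulo $X_1^{K^m+1}$ and form a group. Write $E^+(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $E^-(b)=\left(\begin{smallmatrix}1&0\\b&1\end{smallmatrix}\right)$. The \emph{base graph} $H$ is bipartite, and each side is a copy of $R^{2\times2}$. A left vertex $u$ and a right vertex $v$ are adjacent if, for some $a\in A$,
\[
\mathrm{Id}+X_1v=(\mathrm{Id}+X_1u)\,E^+(X_1a)\,E^-(X_1a).
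\]
The edge determines $a$, so $H$ is regular of degree $D=p^{K^{m_0}}$. With the Kronecker symbol $\delta_{ij}$, adjacency amounts to four equations in $R$:
\begin{equation}\label{adj}
v_{i2}-u_{i2}=a(\delta_{i1}+X_1u_{i1}),\qquad v_{i1}-u_{i1}=a(\delta_{i2}+X_1v_{i2})\qquad(i=1,2).
\end{equation}

\subsection{Records}
Each equation in \eqref{adj} has the form $g-g'=a(\delta+X_1g'')$, where $g,g',g''$ are entries of $u$ or $v$. Let $P$ be the vector space of tuples of polynomials with the following components:
\begin{itemize}
\item the eight entries of $u$ and $v$, all reduced, and an element $a\in A$;
\item for each of the four equations and each $i\in[m]$, a polynomial $f_i$ of degree less than $K$ in each of $X_1,\dots,X_i$ and less than $2K$ in each other variable, and a polynomial $f'_i$ of degree less than $3K$ in each variable.
\end{itemize}
An element of $P$ is a \emph{record} if, for each of the four equations, it satisfies the polynomial identities
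\begin{equation}\label{ident}
f'_i=f_i\Theta_i\quad(i\in[m]),\qquad g-g'-\sum_if'_i=a(\delta+X_1g'').
\end{equation}
Both sides of each identity have degree less than $3K$ in every variable.

\begin{lemma}
Records correspond bijectively to the edges of $H$.
\end{lemma}
\begin{proof}
A record satisfies \eqref{adj} in $R$, so it gives an edge. Conversely, fix an edge and one of its equations. The polynomial $g-g'-a(\delta+X_1g'')$ has degree at most $2K-1$ in $X_1$ and at most $2K-2$ in the other variables. Divide it by $\Theta_1$ as a polynomial in $X_1$, divide the remainder by $\Theta_2$ as a polynomial in $X_2$, and so on. Step $i$ raises the degree in $X_{i+1}$ by at most one, so the quotients $f_i$ obey the degree bounds. The last remainder is reduced and vanishes in $R$, so it is zero. Hence a record exists.

For uniqueness, suppose that $\sum_if_i\Theta_i=0$ and that $f_i$ is the first nonzero coefficient. Then $f_i\Theta_i$ has degree at least $K$ in $X_i$, whereas all later terms have degree less than $K$ in $X_i$. This is impossible.
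\end{proof}

From now on $E(H)$ is regarded as a subset of $P$.

\subsection{Tables}\label{sectab}
For $i\in[m]$ and $y\in\F$, let $\pi_{i,y}$ substitute $X_i+y$ for $X_i$ in every component and then reduce modulo $X_i^s$. For $I\subseteq[m]$, let $P_I\subseteq P$ consist of the tuples of degree less than $s$ in each $X_i$ with $i\notin I$. For $i\in I$ we obtain linear maps $\pi_{i,y}:P_I\to P_{I\setminus\{i\}}$, and maps with different $i$ commute. For $\alpha\in\F^{[m]\setminus I}$, let $\pi_\alpha:P\to P_I$ be the composition of the maps $\pi_{i,\alpha_i}$.

For $z\subseteq P$ and $|I|\le2$, define the \emph{table}
\[
T_I(z)=\{(\alpha,x):\ x\in\pi_{\alpha*}z\}\ \subseteq\ \F^{[m]\setminus I}\times P_I.
\]
The constant terms of $\pi_\alpha x$, for $\alpha\in\F^m$, are the values at $\alpha$ of the components of $x$. Hence, for each of the $4(m+1)$ identities \eqref{ident}, there are a linear map $\chi:\F^m\times P_\emptyset\to\F^4$ and a subset $\Omega_\chi$ of its image such that
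\[
x\text{ satisfies the identity at the point }\alpha\iff\chi(\alpha,\pi_\alpha x)\in\Omega_\chi.
\]
For example, the identity $f'_i=f_i\Theta_i$ with $i<m$ needs only $\alpha_i,\alpha_{i+1},f_i(\alpha),f'_i(\alpha)$. For each identity and each $\omega\in\Omega_\chi$ we add the table
\[
T_{\chi,\omega}(z)=T_\emptyset(z)\cap\chi^{-1}(\omega).
\]

Every table is additive in $z$ and lies in a fixed affine space, its \emph{domain}. The domain is $\F^{[m]\setminus I}\times P_I$ or $\chi^{-1}(\omega)$, respectively. There are at most $\Gamma$ tables. Each domain has dimension at most
\[
m+(8m+9)s^m(3K)^2\ \le\ \kappa^*:=2^{3L^{3/4}\log L}.
\]

\subsection{Sketches}
Fix a target dimension $d_0$. In this section a \emph{family} is a finite set of linear maps $\F^\kappa\to\F^{d_0}$.

\begin{definition}
A family $\cB$ is \emph{separating} if every nonempty $Z$ with $|Z|\le W$ has $\beta_*Z\ne\emptyset$ for some $\beta\in\cB$.

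For a family $\cF$ and a set $Z\subseteq\F^\kappa$ of any size, let $\|Z\|_\cF=\max_{f\in\cF}|f_*Z|$. Given $\lambda\ge1$, call $Z$ \emph{light} if $\|Z\|_\cF\le W/(2\lambda)$. The family is \emph{$\lambda$-rigid} if every light $Z$ has a \emph{decoding}, that is, a set $\hat Z$ with $|\hat Z|\le\lambda\|Z\|_\cF$ and $f_*\hat Z=f_*Z$ for all $f\in\cF$.

The dimension $\kappa$ is \emph{$(\tau,\lambda)$-compressible} if there is a separating family $\cB$ such that, for every linear $M:\F^\kappa\to\F^\kappa$, some $\lambda$-rigid family of at most $\tau$ maps contains $\beta$ and $\beta\circ M$ for all $\beta\in\cB$.
\end{definition}

The purpose of the maps $M$ is to make linear relations survive decoding.

\begin{lemma}\label{inherit}
Let $\kappa$ be $(\tau,\lambda)$-compressible, with separating family $\cB$, and let $\cM$ be a nonempty finite set of affine maps $\F^\kappa\to\F^\kappa$. There is a $\lambda$-rigid family $\cF\supseteq\cB$ with $|\cF|\le\tau|\cM|$ and the following properties.
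\begin{enumerate}
\item Suppose that $\sum_jM_{j*}Z_j=B$, where the $Z_j$ are light, $M_j\in\cM\cup\{\mathrm{id}\}$, and $|B|+\sum_j|\hat Z_j|\le W$. Then $\sum_jM_{j*}\hat Z_j=B$.
\item If a light set $Z$ lies in an affine subspace, and $\cM$ contains a projection onto that subspace, then $\hat Z$ lies in it too.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cF$ be the union of the rigid families given by the linear parts of the maps in $\cM$. A light set has a decoding in each of these families. Any two of the decodings have size at most $W/2$ and have the same images under $\cB$, so they are equal. Hence $\cF$ is $\lambda$-rigid.

A translation is a bijection, so $(\beta\circ M)_*\hat Z=(\beta\circ M)_*Z$ for all $\beta\in\cB$ and $M\in\cM\cup\{\mathrm{id}\}$. In the first assertion, the set $B+\sum_jM_{j*}\hat Z_j$ therefore has size at most $W$ and empty images under $\cB$. So it is empty. The second assertion is the first one applied to $M_*Z+Z=\emptyset$.
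\end{proof}

The next theorem is proved in Section~\ref{seccomp}.

\begin{theorem}\label{comp}
There are $d_0$ with $p^{d_0}\le W\Gamma$ and $\kappa\ge\kappa^*$ such that $\kappa$ is $(\tau,\lambda)$-compressible with $\tau,\lambda\le\Gamma^{O(1)}$.
\end{theorem}

\subsection{Labels and the Point Set}\label{seclab}
Take $d_0,\kappa,\tau,\lambda$ from Theorem~\ref{comp}, and embed each space $\F^{[m]\setminus I}\times P_I$, $|I|\le2$, linearly in $\F^\kappa$. Let $\theta_1$ be the map on $P$ that keeps the entries of $u$ and sets all other components to zero. Let $\theta_2$ do the same for $v$. Let $\cM$ consist of affine extensions to $\F^\kappa$ of the following maps:
\begin{enumerate}
\item $(\alpha,x)\mapsto((\alpha,y),\pi_{i,y}x)$ on the domain of $T_I$, for $|I|\le2$, $i\in I$ and $y\in\F$, where $(\alpha,y)$ extends $\alpha$ by $\alpha_i=y$;
\item $(\alpha,x)\mapsto(\alpha,\theta_jx)$ on the domain of $T_\emptyset$, for $j=1,2$;
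\item a projection onto the domain of each table.
\end{enumerate}
We have $|\cM|\le\Gamma$. Let $\cF$ be the family of Lemma~\ref{inherit}. The \emph{label} of $z\subseteq P$ is
\[
\phi(z)=\big(f_*T(z)\big)_{T,f}\in\{0,1\}^{N_0},
\]
where $T$ ranges over all tables and $f$ over $\cF$. The map $\phi$ is additive. The label of a single element has Hamming weight at most $w:=p^m\cdot|\cF|\cdot(\text{number of tables})$. There is an absolute constant $c_1\ge1$ such that
\begin{equation}\label{sizes}
\lambda\le\Gamma^{c_1},\qquad w\le p^m\Gamma^{c_1},\qquad N_0\le W\Gamma^{c_1}.
\end{equation}

Fix a vertex $v_0$ of $H$. The \emph{point set} $Q$ consists of the labels $\phi(z)$, where $z$ is the sum modulo $2$ of the edges of a walk in $H$ that starts at $v_0$.

\section{Analysis}\label{sec3}

We first prove the gluing lemma. We then use it twice, to prove Theorem~\ref{comp} and to decode labels. The last two subsections derive the theorems of the introduction.

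\subsection{Grids and Gluing}\label{secglue}
Let $\eps=10^{-3}$. Suppose we have finite vector spaces $V_I$ for $I\subseteq[k]$, finite seed sets $Y_1,\dots,Y_k$, and linear maps $\pi_{i,y}:V_I\to V_{I\setminus\{i\}}$ for $i\in I$ and $y\in Y_i$. Suppose that maps in different directions $i$ commute.

A \emph{face} $\alpha$ assigns seeds to the directions outside some set $I$. Its dimension is $|I|$, and $\pi_\alpha:V_{[k]}\to V_I$ is the corresponding composition. An element $x\in V_{I\setminus\{i\}}$ at seed $a\in Y_i$ \emph{agrees} with an element $x'\in V_{I\setminus\{j\}}$ at seed $b\in Y_j$ if $\pi_{j,b}x=\pi_{i,a}x'$.

\begin{definition}
These data form a \emph{grid} if the following hold for every $I$.
\begin{itemize}
\item[(G1)] For $i\in I$, the family $(\pi_{i,y})_{y\in Y_i}$ is $(W,\eps)$-lossless on $V_I$.
\item[(G2)] Let $i,j,l\in I$ be distinct, let $a\in Y_i$, and let $B\subseteq Y_j$ and $C\subseteq Y_l$ each contain more than half of the seeds. Let $x_a\in V_{I\setminus\{i\}}$, $x_b\in V_{I\setminus\{j\}}$ $(b\in B)$ and $x_c\in V_{I\setminus\{l\}}$ $(c\in C)$ be such that any two in different directions agree. Then some $x\in V_I$ has $\pi_{j,b}x=x_b$ and $\pi_{l,c}x=x_c$ for all $b\in B$ and $c\in C$.
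\end{itemize}
\end{definition}

\begin{lemma}\label{glue}
Consider a grid with $k\ge2$ directions. Suppose that each face $\alpha$ of dimension at most $2$ carries a subset $Z_\alpha$ of its space, of size at most $r$, where $6^kr\le W$. Suppose that these sets are consistent, meaning that $(\pi_{i,y})_*Z_\alpha=Z_{(\alpha,y)}$ for every unassigned direction $i$ and every $y\in Y_i$. Then there is $Z\subseteq V_{[k]}$ with $|Z|\le6^kr$ and $\pi_{\alpha*}Z=Z_\alpha$ for all these faces.
\end{lemma}

We begin with three directions. Fix $I$ and three of its elements, which we call $1,2,3$. We write $a,b,c$ for their respective seeds and put $J_i=|Y_i|$. Suppose we have sets $Z_a\subseteq V_{I\setminus\{1\}}$, $Z_b\subseteq V_{I\setminus\{2\}}$ and $Z_c\subseteq V_{I\setminus\{3\}}$, all of size at most $W$. Suppose that $Z_a$ and $Z_b$ have the same image $Z_{ab}$ in $V_{I\setminus\{1,2\}}$, and likewise for the other two pairs of directions. Let $\mu_i$ be the average size of the sets in direction $i$.

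\begin{claim}\label{one}
If some set is nonempty, there is $\xi\in V_I$ such that $\pi_{2,b}\xi\in Z_b$ for at least $90\%$ of the seeds $b$, and $\pi_{3,c}\xi\in Z_c$ for at least $90\%$ of the seeds $c$.
\end{claim}
\begin{proof}
The sets $Z_a,Z_b,Z_c$ have a common image $Z_{abc}$ in $V_{I\setminus\{1,2,3\}}$. Let $\nu$ be its average size. Two applications of (G1) give $(1-2\eps)\mu_i\le\nu\le\mu_i$ for each $i$. In particular all these averages are positive.

An element of $Z_{abc}$ has an odd number of preimages in each of $Z_a,Z_b,Z_c$. Call it \emph{clean} if it has exactly one in each. At most $(|Z_a|-|Z_{abc}|)/2$ elements have three or more preimages in $Z_a$, and similarly for $b$ and $c$. So the average number of clean elements is at least
\[
\nu-\eps(\mu_1+\mu_2+\mu_3)\ \ge\ (1-6\eps)\mu_i\qquad(i=1,2,3).
\]

A \emph{sheet} is an element of one of the given sets, tagged with its direction and seed. The three preimages of a clean element form a \emph{triangle}, and two sheets are \emph{neighbors} if they share a triangle. The number of triangles satisfies
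\begin{equation}\label{tri}
N_\triangle\ge(1-6\eps)\mu_iJ_1J_2J_3\qquad(i=1,2,3).
\end{equation}

Let $(x,y,z)$ be a triangle at $(a,b,c)$. Then $x$ is the only element of $Z_a$ above $\pi_{2,b}x$, so $\pi_{2,b}x\in Z_{ab}$. Some element of $Z_b$ lies above this point, and by cleanness $y$ is the only one. The same applies to the other pairs of directions. Thus neighbors agree, and a sheet has at most one neighbor at each seed.

It follows that there are at most $\mu_2J_2J_3$ neighboring pairs $(y,z)$ in directions $2$ and $3$. Count the quadruples $(x,x',y,z)$ in which both $(x,y,z)$ and $(x',y,z)$ are triangles. By Cauchy--Schwarz and \eqref{tri}, their number is at least
\[
\frac{N_\triangle^2}{\mu_2J_2J_3}\ \ge\ 0.98\,(\mu_1J_1)\,J_1J_2J_3.
\]
There are $\mu_1J_1$ sheets in direction $1$. Fix one, $x$, that is the first entry of at least $0.98J_1J_2J_3$ quadruples. Let $y_b$ and $z_c$ denote its neighbors at $b$ and $c$, where these exist. Call $(a,b,c)$ \emph{fine} if $y_b$ and $z_c$ exist and have a common neighbor at $a$. A quadruple starting with $x$ is determined by the seeds of its other three entries. Hence at least $98\%$ of all triples are fine.

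Call a seed $b$ or $c$ \emph{good} if at least $80\%$ of the triples containing it are fine. In each of the two directions at least $90\%$ of the seeds are good. Fix good $b$ and $c$, and choose $a,b',c'$ uniformly at random. With probability at least $0.58$, the triples $(a,b,c')$, $(a,b',c')$ and $(a,b',c)$ are all fine. In that case $y_b,z_{c'},y_{b'},z_c$ all have the same neighbor at $a$. So the points $\pi_{3,c}y_b$ and $\pi_{2,b}z_c$ collide under $\pi_{1,a}$ for more than half of the seeds $a$. By (G1) they are equal.

Thus $y_b$ and $z_c$ agree for all good $b,c$, and they all agree with $x$. Now (G2) provides $\xi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{glue}]
We extend the sets to faces of larger dimension. Suppose that consistent sets of size at most $r'=6^{d-2}r$ are given on all faces of dimension at most $d$, where $2\le d<k$. Let $\alpha$ be a face of dimension $d+1$, and choose three of its unassigned directions.

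Apply Claim~\ref{one} to the sets on the subfaces of $\alpha$ in these three directions. Add the projection of $\xi$, modulo $2$, to every one of these sets. Their images still match in pairs, and $\mu_1+\mu_2+\mu_3$ changes by at most $1-0.8-0.8=-0.6$. Repeat this. The sum starts at $3r'$ or less, so there are at most $5r'$ rounds. No set ever has more than $6r'\le W$ elements, so the claim applies until all the sets are empty. Let $Z_\alpha$ be the sum of the singletons $\{\xi\}$ that were used. It has size at most $5r'$, and it has the required images in the three chosen directions.

Let $j$ be another unassigned direction and let $y\in Y_j$. The set $(\pi_{j,y})_*Z_\alpha+Z_{(\alpha,y)}$ has size at most $6r'\le W$. By consistency, its images in the first chosen direction are all empty. By (G1) it is empty. This completes the step, and the face of dimension $k$ gives $Z$.
\end{proof}

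\subsection{Compression}\label{seccomp}

\begin{lemma}\label{step}
Let $\kappa'$ be $(\tau,\lambda)$-compressible. Let $u,b\ge1$, $k,h\ge2$ and $s_1\ge4000$ be integers with
\[
h^{s_1}>2W,\qquad J:=8000\,s_1h(s_1+kb)\le p,\qquad(s_1+1+2b)u\le\kappa'.
\]
Then $\kappa=kbu$ is $(\tau J^{O(k)},6^k\lambda)$-compressible, for the same $d_0$.
\end{lemma}
\begin{proof}
Let $U=\F^u$, and fix $Y\subseteq\F$ with $|Y|=J$. We identify $U^d$ with the polynomials of degree less than $d$ with coefficients in $U$. By Theorem~\ref{KT}, the remainders modulo $(X-y)^{s_1}$, $y\in Y$, form a $(W,\eps/2)$-lossless family on $U^d$ for every $d\le s_1+kb$.

A vector of $\F^\kappa=U^{kb}$ consists of $k$ \emph{chunks} $x_1,\dots,x_k\in U^b$. Let $\Sigma=U^{s_1+1}$ be the \emph{accumulator} space, and put
\[
V_I=\Sigma\oplus\bigoplus_{i\in I}U^b.
\]
Fix linear embeddings in $\F^{\kappa'}$ of the spaces $V_I$ with $|I|\le2$. Let $g_y:U^{kb}\to U^{s_1}\subseteq\Sigma=V_\emptyset$ be the remainder maps. Let $\cB'$ be the separating family for $\kappa'$. Then $\cB=\{\beta\circ g_y:\beta\in\cB',\,y\in Y\}$ is separating.

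Now let a linear map $M$ on $\F^\kappa$ be given. Call the $2J$ maps $g_y$ and $g_y\circ M$ the \emph{targets}.

\emph{The grid.} Each seed $y$ of direction $i$ specifies a linear map $A_y:U^b\to\Sigma$. The map $\pi_{i,y}$ deletes the chunk $x_i$ and replaces the accumulator $\sigma$ by $\sigma+A_yx_i$. Such maps commute. There are two kinds of seeds.
\begin{itemize}
\item For each $j\in[s_1+1]$ there are $J$ seeds \emph{of type $j$}, one for each $y\in Y$. This seed writes $X^{s_1}x_i\bmod(X-y)^{s_1}$ into the $s_1$ blocks of $\Sigma$ other than block $j$.
\item There are $2J$ \emph{special} seeds, the restrictions of the targets to chunk $i$.
\end{itemize}

A seed of type $j$ leaves block $\sigma_j$ and the other chunks unchanged. If $\sigma'$ denotes the rest of the accumulator, it replaces $(\sigma',x_i)$ by the remainder of $\sigma'+X^{s_1}x_i$. Splitting a set according to the unchanged coordinates shows that the seeds of each type form a $(W,\eps/2)$-lossless family. The special seeds are a fraction $2/(s_1+3)\le\eps/2$ of all seeds. This proves (G1).

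In (G2), agreement with $x_a$ shows that chunk $l$ of $x_b$ does not depend on $b$, and that chunk $j$ of $x_c$ does not depend on $c$. Agreement of all the pairs $x_b,x_c$ does the same for the other chunks. Call the common chunks $\xi_1,\xi_2,\dots$. The accumulators satisfy $\sigma_b+A_c\xi_l=\sigma_c+A_b\xi_j$. Hence $\sigma=\sigma_b-A_b\xi_j=\sigma_c-A_c\xi_l$ does not depend on $b$ or $c$, and $(\sigma,\xi)$ is the required element.

\emph{The family.} For each face $\alpha$ of dimension at most $2$, define $f_\alpha:\F^\kappa\to\F^{\kappa'}$ by $f_\alpha(x)=\pi_\alpha(0,x)$. Let $\cM$ contain a projection onto the image of each $f_\alpha$, and a linear extension of each map $\pi_{i,y}$ on each $V_I$ with $|I|\le2$. Let $\cF'$ be the family that Lemma~\ref{inherit} gives for $\kappa'$ and $\cM$. Put
\[
\cF=\{f\circ f_\alpha:\ f\in\cF',\ \dim\alpha\le2\}.
\]
Both $|\cM|$ and the number of faces are $J^{O(k)}$, so $|\cF|\le\tau J^{O(k)}$. Each target equals $f_\alpha$ for the face that uses its special seed in every direction. So $\cF$ contains $\beta$ and $\beta\circ M$ for all $\beta\in\cB$.

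\emph{Rigidity.} Let $Z\subseteq\F^\kappa$ have $r=\|Z\|_\cF\le W/(2\cdot6^k\lambda)$. Each set $f_{\alpha*}Z$ is light for $\cF'$. Let $Z_\alpha$ be its decoding, of size at most $\lambda r$. By Lemma~\ref{inherit}, $Z_\alpha$ lies in the image of $f_\alpha$, and the sets $Z_\alpha$ are consistent. Lemma~\ref{glue} gives $\hat Z\subseteq\Sigma\oplus\F^\kappa$ with $|\hat Z|\le6^k\lambda r$ and $\pi_{\alpha*}\hat Z=Z_\alpha$.

It remains to show that all elements of $\hat Z$ have accumulator zero. Fix $j$, and let $Z'$ consist of the elements with $\sigma_j\ne0$. Let $\alpha$ assign a seed of type $j$ to every direction. Then $\pi_\alpha$ preserves $\sigma_j$, and $Z_\alpha$ lies in the image of $f_\alpha$, on which $\sigma_j=0$. Hence $\pi_{\alpha*}Z'=\emptyset$ for every such $\alpha$. The seeds of type $j$ are lossless in each direction, so $Z'=\emptyset$.

Thus $\hat Z$ is a subset of $\F^\kappa$ with $f_{\alpha*}\hat Z=Z_\alpha$ for all $\alpha$. It has the same images as $Z$ under $\cF$.
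\end{proof}

\begin{proof}[Proof of Theorem~\ref{comp}]
We apply Lemma~\ref{step} once with a large $h$, which keeps $p^{d_0}$ close to $W$. We then apply it many times with $h=2$, which keeps $J$ small.

For the first application take
\[
u=1,\quad h=\lfloor p/L^2\rfloor,\quad s_1=\Big\lceil\frac{L+2}{\log h}\Big\rceil=\Theta(L^{3/4}),\quad b=\lceil\sqrt L\rceil,\quad k=4b,
\]
and let $d_0=s_1+1+2b$. Then $J=O(L^{7/4}h)\le p$, and
\[
p^{d_0}=h^{s_1}(p/h)^{s_1}p^{1+2b}\le4Wh\cdot(2L^2)^{s_1}p^{1+2b}\le W\Gamma.
\]
The dimension $d_0$ is $(2,1)$-compressible, with $\cB=\{\mathrm{id}\}$, the family $\{\mathrm{id},M\}$ and $\hat Z=Z$. By the lemma, the dimension $4b^2\ge3(L+3)$ is compressible with both parameters $2^{O(L^{3/4})}$.

For the later applications take $h=2$, $s_1=L+2$, $b=L+3$, $k=6$, and successively $u=1,2,4,\dots$. Now $J=O(L^2)\le p$. Each application passes from a dimension of at least $3(L+3)u$ to the dimension $6(L+3)u$, and it multiplies both parameters by $L^{O(1)}$. After $O(L^{3/4}\log L)$ applications the dimension exceeds $\kappa^*$, and both parameters are $\Gamma^{O(1)}$.
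\end{proof}

\subsection{Decoding the Labels}
We return to the notation of Section~\ref{sec2}.

\begin{lemma}\label{tensor}
The spaces $P_I$ and maps $\pi_{i,y}$ of Section~\ref{sectab} form a grid. Moreover, every $z\subseteq P$ with $|z|\le W$ satisfies
\begin{equation}\label{spread}
|T_\emptyset(z)|\ge p^m|z|/2.
\end{equation}
\end{lemma}
\begin{proof}
Regard an element of $P_I$ as a polynomial in $X_i$ of degree less than $3K$, with vector coefficients. The map $\pi_{i,y}$ has the same fibers as the remainder modulo $(X_i-y)^s$. By Theorem~\ref{KT} with $h=2$, these maps are $(W,\eps_0)$-lossless with $\eps_0=24sK/p=O(L^{-2})$. This gives (G1). Applying it in all $m$ directions gives \eqref{spread}, since $(1-\eps_0)^m\ge1/2$.

We check (G2) on each component separately. A component of $P_I$ ranges over a tensor product $U_j\otimes U_l\otimes U$, where $U_j$ and $U_l$ are spaces of polynomials in $X_j$ and $X_l$ of degree less than $3K$. The maps $\pi_B=(\pi_{j,b})_{b\in B}$ on $U_j$ and $\pi_C=(\pi_{l,c})_{c\in C}$ on $U_l$ are injective, because $|B|,|C|>p/2\ge3K$. The array $(\pi_{l,c}x_b)_{b,c}=(\pi_{j,b}x_c)_{b,c}$ lies in the images of both $\mathrm{id}\otimes\pi_C\otimes\mathrm{id}$ and $\pi_B\otimes\mathrm{id}\otimes\mathrm{id}$. It therefore equals $(\pi_B\otimes\pi_C\otimes\mathrm{id})x$ for some $x$. Injectivity gives $\pi_{j,b}x=x_b$ and $\pi_{l,c}x=x_c$.
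\end{proof}

For $z\subseteq E(H)$, let $\partial z$ be the set of vertices of odd degree in $z$. Put $\Lambda=2\Gamma^{2c_1}$. The set $z$ in the next lemma may be arbitrarily large.

\begin{lemma}\label{decode}
Let $z\subseteq E(H)$ satisfy $|\partial z|\le2$ and $|\phi(z)|\le W/\Gamma^{c_1+1}$. Then there is $z'\subseteq E(H)$ with
\[
\phi(z')=\phi(z),\qquad\partial z'=\partial z,\qquad|z'|\le\Lambda|\phi(z)|/w.
\]
\end{lemma}
\begin{proof}
Every table $T(z)$ is light. Its decoding $\hat T$ lies in the domain of $T$ and has size at most $\lambda|\phi(z)|\le W/\Gamma$. Each relation used below has at most $p^4+1$ terms, and its right-hand side has size at most $2p^m\le W/2$. So Lemma~\ref{inherit} applies to all of them.

\emph{Gluing.} For $i\in I$, the table $T_{I\setminus\{i\}}(z)$ is the sum over $y\in\F$ of the images of $T_I(z)$ under the maps of the first kind in Section~\ref{seclab}. The decodings satisfy the same relation. This means that the sets $Z_\alpha=\{x:(\alpha,x)\in\hat T_I\}$ are consistent. Since $6^m\le\Gamma/2$, Lemma~\ref{glue} gives $z'\subseteq P$ with $|z'|\le W/2$ and $T_I(z')=\hat T_I$ for all $|I|\le2$. By \eqref{spread} and \eqref{sizes},
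\[
|z'|\le2|\hat T_\emptyset|/p^m\le2\lambda|\phi(z)|/p^m\le\Lambda|\phi(z)|/w.
\]

\emph{The label.} Fix an identity, with its map $\chi$. All elements of $z$ are records, so $T_\emptyset(z)=\sum_{\omega\in\Omega_\chi}T_{\chi,\omega}(z)$. Hence $T_\emptyset(z')=\sum_{\omega\in\Omega_\chi}\hat T_{\chi,\omega}$. The summands lie in the disjoint sets $\chi^{-1}(\omega)$. It follows that
\[
T_\emptyset(z')\subseteq\chi^{-1}(\Omega_\chi)\qquad\text{and}\qquad T_{\chi,\omega}(z')=\hat T_{\chi,\omega}.
\]
Thus $T(z')=\hat T$ for every table, and $\phi(z')=\phi(z)$.

\emph{The elements of $z'$ are records.} Let $z''$ consist of the elements of $z'$ that violate the fixed identity. The other elements contribute only entries of $\chi^{-1}(\Omega_\chi)$, so $T_\emptyset(z'')\subseteq\chi^{-1}(\Omega_\chi)$ as well. Each entry of $T_\emptyset(z'')$ thus comes from an element of $z''$ and a point at which that element satisfies the identity. A false identity holds on at most a fraction $3Km/p\le1/4$ of $\F^m$. So $|T_\emptyset(z'')|\le p^m|z''|/4$, and \eqref{spread} forces $z''=\emptyset$. Hence $z'\subseteq E(H)$.

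\emph{The boundary.} The sets $\theta_{1*}z$ and $\theta_{2*}z$ are the left and right parts of $\partial z$. The map $\theta_j$ commutes with every $\pi_\alpha$. So the corresponding map of the second kind sends $T_\emptyset(z)$ to $B=T_\emptyset(\theta_{j*}z)$, and $|B|\le2p^m$. By Lemma~\ref{inherit} it also sends $T_\emptyset(z')$ to $B$. Hence $T_\emptyset(\theta_{j*}z'+\theta_{j*}z)=\emptyset$, and \eqref{spread} gives $\theta_{j*}z'=\theta_{j*}z$.
\end{proof}

\subsection{Girth, Degree and Dimension}\label{secpar}

\begin{lemma}\label{girth}
The girth of $H$ is greater than $K^{m-m_0}$.
\end{lemma}
\begin{proof}
Consider a cycle of length $2j$ that starts at a left vertex and uses $a_1,\dots,a_{2j}\in A$. Cyclically consecutive $a_i$ are distinct. Put $b_i=X_1a_i$. Multiplying the matrices along the cycle and conjugating by $E^+(b_1)$ gives
\[
E^-(b_1-b_2)E^+(b_3-b_2)\cdots E^-(b_{2j-1}-b_{2j})E^+(b_1-b_{2j})\equiv\mathrm{Id}\pmod{X_1^{K^m+1}}.
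\]
Each of the $2j$ arguments is a polynomial in $X_1$ of degree between $1$ and $K^{m_0}$. Multiply the row $(0,1)$ by these factors in turn, over $\F[X_1]$. By induction, the degree of the entry just changed is the sum of the degrees of the arguments so far. The final row thus has degree between $1$ and $2jK^{m_0}$. It is congruent to $(0,1)$, so $2jK^{m_0}>K^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{graph}]
Take $c=5c_1+5$, and let $L$ be the largest integer with $W\Gamma^{c_1}\le N$. Then $N\le W\Gamma^{c_1+1}$ and $\Gamma^c\le\Delta$. Put $\rho=\Lambda r$. Let $m$ be the largest integer with $rp^m\Gamma^{2c_1+1}\le W$. The assumption $r^2\Delta\le N$ ensures that $m\ge3$. Let $j$ be the least integer with $K^j\ge4\rho$, and put $m_0=m-j$. Since $(p/K)^m\le(2L^3)^m\le\Gamma$, we have
\[
K^m\ge\frac{W}{r\Gamma^{2c_1+3}},\qquad K^j\le r\Gamma^{2c_1+1},\qquad\text{so}\qquad K^{m_0}\ge\frac N{r^2\Delta}\ge1.
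\]
Thus $m_0\ge0$ and $\log D\ge N/(r^2\Delta)$. By Lemma~\ref{girth}, the girth of $H$ exceeds $4\rho$. By \eqref{sizes}, $rw\le W/\Gamma^{c_1+1}$ and $N_0\le N$. We pad the points with zeros to length $N$.

Take two walks from $v_0$ that end at $v$ and $v'$ and have labels $x,x'\in Q$, with $|x+x'|\le rw$. Apply Lemma~\ref{decode} to the sum of their edge sets. We obtain $z'$ with
\[
\phi(z')=x+x',\qquad\partial z'=\{v\}+\{v'\},\qquad|z'|\le\Lambda|x+x'|/w\le\rho.
\]
This set is too small to contain a cycle. So it is a path from $v$ to $v'$, which is empty if $v=v'$.

If $x=x'$, then $z'$ is empty and $v=v'$. So every point of $Q$ lies over a well-defined vertex of $H$. Define $G$ by joining a point $x$ over $v$ to $x+\phi(\{e\})$, for each edge $e$ at $v$. Then $G$ is a connected covering graph of a component of $H$. It is therefore $D$-regular, with girth greater than $4\rho$. Adjacent points are at Hamming distance at most $w$.

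For general $x,x'$ as above, the lift of the path $z'$ that starts at $x$ ends at $x+\phi(z')=x'$. This proves the third assertion. If $x\ne x'$, then $|z'|\ge1$, so $|x+x'|\ge w/\Lambda\ge w/\Delta$. The same bound is trivial for pairs with $|x+x'|>rw$.
\end{proof}

\subsection{Number of Edges and Weight}

\begin{lemma}\label{count}
Let $G$ be a graph of girth greater than $4\rho$ on a finite subset $Q$ of a normed space. Suppose that adjacent points are at distance at most $\delta$, and that points at distance at most $2t\delta$ are within $\rho$ steps in $G$. Then every Steiner $t$-spanner $S$ for $Q$ has at least $|E(G)|$ arcs.
\end{lemma}
\begin{proof}
Orient each edge $xy$ of $G$, and fix a path $\Pi_{xy}$ from $x$ to $y$ in $S$ of weight at most $t\delta$. Give each vertex $\sigma$ on these paths an \emph{anchor} $\bar\sigma\in Q$. If $\sigma\in Q$, let $\bar\sigma=\sigma$. Otherwise let $\bar\sigma$ be the first vertex of one of the chosen paths through $\sigma$. In both cases $d_S(\bar\sigma,\sigma)\le t\delta$. If $\sigma$ lies on $\Pi_{xy}$, then $\|\bar\sigma-y\|\le d_S(\bar\sigma,y)\le2t\delta$, so $\bar\sigma$ is within $\rho$ steps of $y$ in $G$.

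For points $x',x''$ in one component of $G$, let $[x',x'']\in\F_2^{E(G)}$ be the edge set of a fixed shortest path between them. To each arc $(\sigma,\sigma')$ of a chosen path assign the vector $[\bar\sigma,\bar\sigma']$. If the arc lies on $\Pi_{xy}$, then
\[
[\bar\sigma,\bar\sigma']+[\bar\sigma,y]+[\bar\sigma',y]
\]
has even degrees and at most $4\rho$ edges, so it is empty. The vectors of the arcs of $\Pi_{xy}$ therefore sum to $[x,y]+[y,y]=\{xy\}$. So the vectors assigned to the arcs span $\F_2^{E(G)}$.
\end{proof}

\head{Deriving Theorems~\ref{main} and~\ref{lq}.}
Let $1\le q\le2$; Theorem~\ref{main} is the case $q=2$. Put $N=\lfloor\log n\rfloor$ and $r=(2t)^q$, and let $\Delta$ be as in Theorem~\ref{graph}. For large $n$ we have $32\Delta\le\gamma(n)$, and hence
\begin{equation}\label{last}
\frac N{r^2\Delta}\ \ge\ \frac{\log n}{t^{2q}\gamma(n)}.
\end{equation}
If $r^2\Delta>N$, then $n^{1/(t^{2q}\gamma(n))}\le2$, and both claims follow from connectivity. Otherwise take $Q,G,D,w,\rho$ from Theorem~\ref{graph}. By \eqref{last}, $D\ge n^{1/(t^{2q}\gamma(n))}$. The $\ell_q$ distance on the cube is the $q$th root of the Hamming distance. So Lemma~\ref{count} applies with $\delta=w^{1/q}$.

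We have $|Q|\le2^N\le n$. Take $\lfloor n/|Q|\rfloor$ copies of $Q$, spaced more than $2t\delta$ apart along one new coordinate. They contain at least $n/2$ points, and Lemma~\ref{count} applies to their union. Add arbitrary points to reach $n$; in a spanner these act as Steiner vertices for the union. Every Steiner $t$-spanner of the resulting set has at least $Dn/4$ arcs.

For lightness use $Q$ itself. An ordinary $t$-spanner has at least $D|Q|/4$ edges, each of length at least $(w/\Delta)^{1/q}$. Since $G$ is connected, a minimum spanning tree has weight at most $|Q|w^{1/q}$. The lightness is therefore at least $D/(4\Delta)\ge D/\gamma(n)$. \qed

\appendix
\section{Proof of Theorem~\ref{KT}}

The argument is that of Kalev and Ta-Shma \cite{KT22}. We include it because we need vector coefficients and a subset of the seeds.

We may assume $U\ne0$, and we identify $U$ with an extension field of $\F_p$. Let $Z$ be a nonempty set of at most $W$ polynomials, and put $d_1=shd$. For a polynomial $\Phi(X,Y_0,\dots,Y_{s-1})$ write
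\[
\Phi[f]=\Phi(X,f,f',\dots,f^{(s-1)}).
\]
Consider those $\Phi$ of degree less than $d_1$ in $X$ and less than $h$ in each $Y_j$. They form a space of dimension $d_1h^s>2d_1|Z|$, and $\deg\Phi[f]<2d_1$. So some such $\Phi_0\ne0$ has $\Phi_0[f]=0$ for all $f\in Z$.

As long as $\Phi_i$ involves some $Y_j$, let $\Phi_{i+1}$ be its derivative with respect to the highest-indexed such variable. These derivatives are nonzero because $h\le p$. The sequence ends with a nonzero polynomial in $X$ alone. For $f\in Z$, let $i(f)\ge1$ be the first index with $\Phi_{i(f)}[f]\ne0$. Call $y$ \emph{good} for $f$ if $\Phi_{i(f)}[f](y)\ne0$. Fewer than $2d_1$ seeds are bad for $f$.

Suppose that $y$ is good for distinct $f,g\in Z$, and that $f\equiv g\bmod(X-y)^s$. Then $\Phi_i[f](y)=\Phi_i[g](y)$ for all $i$. So $i(f)=i(g)$; call this index $i$. Let $Y_j$ be the highest-indexed variable of $\Phi_{i-1}$, and let $\mu$ be the order of vanishing of $f-g$ at $y$. We have $s\le\mu<p$, so $(f-g)^{(l)}$ has order exactly $\mu-l\ge1$ for every $l<s$. Taylor expansion gives
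\[
\Phi_{i-1}[f]-\Phi_{i-1}[g]\equiv\Phi_i[g]\cdot(f-g)^{(j)}\pmod{(X-y)^{\mu-j+1}}.
\]
The right side has order exactly $\mu-j$ at $y$, but the left side is zero. This is a contradiction.

Hence the polynomials for which $y$ is good have distinct remainders. If $y$ is bad for $b_y$ elements of $Z$, then the image of $Z$ modulo $2$ has at least $|Z|-2b_y$ elements. The average of $b_y$ is at most $2d_1|Z|/|Y|$, and the theorem follows. \qed

\begin{thebibliography}{99}\small

\bibitem{ADDJS93} I.~Alth\"ofer, G.~Das, D.~Dobkin, D.~Joseph, and J.~Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.}, 9:81--100, 1993.

\bibitem{AZ23} A.~Andoni and H.~Zhang. Sub-quadratic $(1+\eps)$-approximate Euclidean spanners, with applications. In \emph{Proc. of FOCS}, 2023.

\bibitem{ADMSS95} S.~Arya, G.~Das, D.~M. Mount, J.~S. Salowe, and M.~Smid. Euclidean spanners: short, thin, and lanky. In \emph{Proc. of STOC}, 1995.

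\bibitem{AGS12} G.~Arzhantseva, E.~Guentner, and J.~\v Spakula. Coarse non-amenability and coarse embeddings. \emph{Geom. Funct. Anal.}, 22, 2012.

\bibitem{BGHMRS15} B.~Barak, P.~Gopalan, J.~H{\aa}stad, R.~Meka, P.~Raghavendra, and D.~Steurer. Making the long code shorter. \emph{SIAM J. Comput.}, 44(5), 2015.

\bibitem{BS06} E.~Ben-Sasson and M.~Sudan. Robust locally testable codes and products of codes. \emph{Random Structures Algorithms}, 28(4), 2006.

\bibitem{ES15} M.~Elkin and S.~Solomon. Optimal Euclidean spanners: really short, thin and lanky. \emph{J. ACM}, 62(5), 2015.

\bibitem{FN22} A.~Filtser and O.~Neiman. Light spanners for high dimensional norms via stochastic decompositions. \emph{Algorithmica}, 84, 2022.

\bibitem{GVZ14} P.~Gopalan, S.~Vadhan, and Y.~Zhou. Locally testable codes and Cayley graphs. In \emph{Proc. of ITCS}, 2014.

\bibitem{GK23} R.~Gotlib and T.~Kaufman. List agreement expansion from coboundary expansion. In \emph{Proc. of ITCS}, 2023.

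\bibitem{GUV09} V.~Guruswami, C.~Umans, and S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM}, 56(4), 2009.

\bibitem{HIS13} S.~Har-Peled, P.~Indyk, and A.~Sidiropoulos. Euclidean spanners in high dimensions. In \emph{Proc. of SODA}, 2013.

\bibitem{KT22} I.~Kalev and A.~Ta-Shma. Unbalanced expanders from multiplicity codes. In \emph{Proc. of APPROX/RANDOM}, 2022.

\bibitem{KP26} R.~Krauthgamer and N.~Petruschka. Towards lower bounds for geometric spanners in high dimension. arXiv:2608.08706, 2026.

\bibitem{Mar82} G.~A. Margulis. Explicit constructions of graphs without short cycles and low density codes. \emph{Combinatorica}, 2, 1982.

\bibitem{Ost12} M.~I. Ostrovskii. Low-distortion embeddings of graphs with large girth. \emph{J. Funct. Anal.}, 262, 2012.

\bibitem{RR98} Y.~Rabinovich and R.~Raz. Lower bounds on the distortion of embedding finite metric spaces in graphs. \emph{Discrete Comput. Geom.}, 19, 1998.

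\bibitem{RS97} R.~Raz and S.~Safra. A sub-constant error-probability low-degree test, and a sub-constant error-probability PCP characterization of NP. In \emph{Proc. of STOC}, 1997.

\bibitem{Vid15} M.~Viderman. A combination of testability and decodability by tensor products. \emph{Random Structures Algorithms}, 46(3), 2015.

\end{thebibliography}
\end{document}
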